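\documentclass[12pt]{article}

\usepackage{amsthm,amssymb,amsmath,amsfonts}
\usepackage[paper=a4paper, margin=2.5cm]{geometry}

\def\RR{\mathbb R}
\def\EE{\mathbb E}
\def\PP{\mathbb P}
\def\id{\mathrm{id}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\tr}{tr}
\newcommand{\op}[1]{\Vert #1\Vert_{op}}
\newcommand{\fl}[1]{\Vert #1\Vert_{\flat}}
\newcommand{\sh}[1]{\Vert #1\Vert_{\sharp}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Creating convexity with two summands via cumulant estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Up to a universal factor, every subgaussian vector in $\RR^n$ is a sum of three
standard Gaussian vectors, and three cannot be replaced by two. We show that two
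Gaussian vectors do suffice, outside an event of probability $\delta$, if the
factor is allowed to be a power of $\log(n/\delta)$. It follows that for every
set $A\subset\RR^n$ of Gaussian measure at least $2/3$, the set
\[
C(\log n)^{54}\,(A+A)
\]
contains a convex body of Gaussian measure at least $1/2$. The bound previously
available for the dilation in this two-summand form of Talagrand's convexity
problem was of order $\sqrt n$. A power of $\log n$ is necessary.
\end{abstract}

\section{Introduction}

Which random vectors can be obtained by adding a few standard Gaussian vectors,
when the summands may depend on each other in an arbitrary way? This question is
the probabilistic side of Talagrand's convexity problem~\cite{T}, which asks
whether a bounded number of Minkowski additions, applied to a set of large
Gaussian measure, must produce a large convex subset.

Three summands are now well understood. Song~\cite{S} showed that the two
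questions are equivalent. Hua, Song and Tudose~\cite{HST} solved both by proving
that a subgaussian vector is a bounded multiple of a sum of three standard
Gaussian vectors. Mazhar~\cite{Ma} deduced that $A+A+A$ contains a convex body
of Gaussian measure at least $1/2$ as soon as $A$ has measure larger than $2/3$.

The present paper is about two summands. Let $\gamma$ be the standard Gaussian
measure on $\RR^n$. Define $L_n$ as the infimum of the numbers $L>0$ such that,
for every closed set $A\subset\RR^n$ with $\gamma(A)\geq 2/3$, the set $L(A+A)$
contains a convex body $K$ with $\gamma(K)\geq1/2$. Talagrand proved
in~\cite[Proposition~2.6]{T} that $L_n$ is unbounded. In the other direction,
$A+A$ always contains a Euclidean ball of constant radius centered at the origin
(see~\cite{S}), so that
\[
L_n\leq C\sqrt n .
\]
We know of no better upper bound in the literature. This leaves open whether
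passing from three summands to two costs a power of the dimension. We show that
it costs only a power of its logarithm.

Call a random vector $X$ in $\RR^n$ \emph{subgaussian} if
\[
\EE e^{\langle\theta,X\rangle}\leq e^{|\theta|^2/2},\quad\forall\theta\in\RR^n .
\]
Such a vector is centered and satisfies $\EE|X|^2\leq n$. Here is our main result.

\begin{theorem}\label{main}
There is a universal constant $C$ with the following property. Let $X$ be a
subgaussian vector in $\RR^n$, let $0<\delta\leq1/2$ and let
\begin{equation}\label{condL}
L\geq C\bigl(\log(n/\delta)\bigr)^{54}.
\end{equation}
Then $X$ can be coupled with two standard Gaussian vectors $\Gamma_1,\Gamma_2$ so that
\[
\PP\bigl(X=L(\Gamma_1+\Gamma_2)\bigr)\geq1-\delta .
\]
\end{theorem}

\begin{remark}
The exceptional event cannot be removed, even when $n=1$. If $X$ is a random sign
and $X=L(\Gamma_1+\Gamma_2)$ almost surely, then
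$\cos(\pi L\Gamma_1)=-\cos(\pi L\Gamma_2)$, although both cosines have positive
expectation. Exact representations by two Gaussian vectors are known in special
cases. An argument of Maurey, recorded by Eldan and Lehec~\cite{EL}, gives one for
the limit of a continuous martingale whose quadratic variation is bounded by the
identity. Song~\cite{S} gives one for Lipschitz images of a Gaussian vector, and
Liu, Sah and Sawhney~\cite{LSS} for a symmetric variable with three values.
\end{remark}

Theorem~\ref{main} has the following consequences for sumsets.

\begin{corollary}\label{cor}
Let $\delta$ and $L$ be as in Theorem~\ref{main}.
\begin{itemize}
\item[(i)] If $A\subset\RR^n$ is a Borel set with $\gamma(A)\geq1/2+\delta$, then
$L(A+A)$ contains a convex body $K$ with $\gamma(K)\geq1/2$.
\item[(ii)] If $A,B\subset\RR^n$ are compact and some subgaussian vector takes its
values in $B$, then $\gamma(A+L^{-1}B)\geq\gamma(A)-\delta$.
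\end{itemize}
\end{corollary}

Half-spaces show that the threshold $1/2$ in the hypothesis of~(i) cannot be
lowered. The dependence on the dimension is also needed, as the following
quantitative form of Talagrand's observation shows.

\begin{proposition}\label{lower}
If $n\geq C$ and $0<L\leq c\sqrt{\log n}$, there is a closed set $A\subset\RR^n$
with $\gamma(A)\geq2/3$ such that $L(A+A)$ contains no convex body of Gaussian
measure at least $1/2$.
\end{proposition}

Thus, for large $n$,
\[
c\,(\log n)^{1/2}\leq L_n\leq C\,(\log n)^{54}.
\]
We have not tried to optimize the exponent $54$, and we do not determine the
exact power of the logarithm.

The paper is organized as follows. In section~2 we split an arbitrary subgaussian
law into pieces which satisfy a strengthened Poincar\'e inequality, and we bound
the cumulants of these pieces. In section~3 we show that each centered piece is
approximately a difference of two Gaussian vectors. Section~4 assembles the
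pieces along a martingale with logarithmically many steps and proves
Theorem~\ref{main}. Corollary~\ref{cor} and Proposition~\ref{lower} are proved in
section~5.

Throughout, $c,C,C_1,\dots$ are positive universal constants, which may change
from line to line. We write $\Gamma$, possibly with an index, for a standard
Gaussian vector in $\RR^n$, and $\gamma_s$ for the law of $\sqrt s\,\Gamma$. In
sections~2 and~3 these vectors are independent of each other and of $X$. The
total variation distance is $d_{TV}(\mu,\nu)=\sup_A|\mu(A)-\nu(A)|$. The indices
of a tensor $T$ are called its \emph{legs}, and $|T|$ is the Euclidean norm of its
entries. We abbreviate $\theta^{\otimes d}$ to $\theta^d$, and write for instance
$T(\cdot,x,\theta^d)$ for a partial contraction. The Hermite tensors $H_d$ are
defined by
$e^{\langle\theta,y\rangle-|\theta|^2/2}=\sum_d\langle H_d(y),\theta^d\rangle/d!$.
A random vector $\zeta$ has \emph{Poincar\'e constant at most $\kappa$} if
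$\var g(\zeta)\leq\kappa\,\EE|\nabla g(\zeta)|^2$ for all locally Lipschitz $g$
whose gradient grows at most polynomially. Recall that these constants add up for
sums of independent vectors, and that a pair of independent vectors has the
larger of the two constants.

\section{The decomposition}

Let $h>0$. A finitely supported random vector $X$, or its law, is called
\emph{$h$-regular} if $X+\sqrt h\,\Gamma$ has Poincar\'e constant at most $2h$ and
if, for every $d\geq2$ and every polynomial $f$ of degree at most $d$,
\begin{equation}\label{reg}
\var f(X)\leq4\sum_{j=1}^{d-1}\frac{h^j}{j!}\,\EE|\nabla^jf(X)|^2 .
\end{equation}
This notion is invariant under translations, and if $X$ is $h$-regular then
$\lambda X$ is $\lambda^2h$-regular. Applying the Poincar\'e inequality to linear
functions gives $\cov(X)\leq h\,\id$.

The important feature of~\eqref{reg} is that the sum stops at $d-1$. For a
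centered vector and a symmetric matrix $M$, it gives
\[
\var\langle MX,X\rangle\leq16h\tr\bigl(M\cov(X)M\bigr).
\]
This is much better than a bound of order $h^2|M|^2$ when the covariance is small,
and it will allow us to divide by the covariance in section~3.

\begin{proposition}\label{decomp}
Let $X$ be a finitely supported subgaussian vector with $\EE|X|^2>0$, and let
$h>0$. Then $X$ can be coupled with a variable $U$, taking finitely many values,
such that all the conditional laws of $X$ given $U$ are $h$-regular and
\[
\EE\bigl|\EE(X\mid U)\bigr|^2\leq
\frac{\EE|X|^2}{h}\,\log\Bigl(e+\frac{4enh}{\EE|X|^2}\Bigr).
\]
\end{proposition}

Decompositions of small entropy into well-behaved pieces go back to
Austin~\cite{A} and Eldan~\cite{E}. We obtain ours by optimizing a functional of
the information bottleneck type~\cite{TPB}. For the Gaussian channel, the relation
between strong data processing and Poincar\'e inequalities is studied in~\cite{KO}.
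To get~\eqref{reg} we use instead the von Neumann entropy of coherent states, which
is a kernel entropy in the sense of~\cite{Bach}.

\begin{proof}
For $x\in\RR^n$, let $\varphi_x$ be the unit vector of $L^2(\RR^n)$ given by
\[
\varphi_x(y)=(2\pi h)^{-n/4}e^{-|y-x|^2/4h}.
\]
Let $\mu$ be the law of $X$ and let $E$ be the span of the vectors $\varphi_x$,
for $x$ in the support of $\mu$. For a law $\nu$ on this support, let
$\mathcal H(\nu)$ be its Shannon entropy and put
\[
\hat\nu=\sum_x\nu(x)\,\varphi_x\otimes\varphi_x,\qquad
\mathcal S(\nu)=-\tr(\hat\nu\log\hat\nu).
\]
A finite decomposition $\nu=\sum_up_u\nu_u$ defines a pair $(U,X)$ with law
$p_u\nu_u(x)$, whose mutual information is
$I(U;X)=\mathcal H(\nu)-\sum_u p_u\mathcal H(\nu_u)$. Holevo's bound~\cite{H} reads
as follows. If $(e_i)$ is an orthonormal basis of $E$ and
$\PP(Z=i\mid U,X)=\langle e_i,\varphi_X\rangle^2$, then
\begin{equation}\label{holevo}
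I(U;Z)\leq\mathcal S(\nu)-\sum_up_u\mathcal S(\nu_u).
\end{equation}

Choose a finite decomposition $\mu=\sum_up_u\nu_u$, with $p_u>0$, which maximizes
\[
\sum_up_u\Bigl(\frac12\mathcal H(\nu_u)-\mathcal S(\nu_u)\Bigr).
\]
It exists because the graph of the continuous function
$\frac12\mathcal H-\mathcal S$ on a simplex has a compact convex hull. Comparison
with the trivial decomposition gives $I(U;X)\leq2\mathcal S(\mu)$.

Consider the orthonormal basis of Hermite functions whose first element is
$\varphi_0$. The squared coordinates of $\varphi_x$ in this basis form the product
of the Poisson laws with means $x_i^2/4h$. The diagonal of $\hat\mu$ is therefore a
law on $\mathbb N^n$ under which the sum of the coordinates has mean
$N=\EE|X|^2/4h$. Now $\mathcal S(\mu)$ is at most the Shannon entropy of this
diagonal, and for a given $N$ the latter is largest for a product of identical
geometric laws. Hence
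\[
\mathcal S(\mu)\leq N\log(1+n/N)+n\log(1+N/n)\leq N\log(e+en/N).
\]
Let $m_u$ be the mean of $\nu_u$. The variational formula for the relative entropy
and the subgaussian hypothesis give
$\langle\theta,m_u\rangle\leq D(\nu_u\Vert\mu)+|\theta|^2/2$. Taking $\theta=m_u$
and averaging over $u$ we get $\EE|m_U|^2\leq2I(U;X)\leq4\mathcal S(\mu)$, which is
the announced inequality.

It remains to show that each piece $\nu=\nu_u$ is $h$-regular. From now on $X$ has
law $\nu$. By maximality, $\nu$ cannot be split with profit. Together
with~\eqref{holevo}, this shows that $I(U;Z)\leq\frac12I(U;X)$ for every
decomposition of $\nu$ and every basis $(e_i)$. Let $g$ satisfy $\EE g(X)=0$, and
split $\nu$ into the two laws $(1\pm\varepsilon g)\nu$ with equal weights. The terms
of order $\varepsilon^2$ yield
\begin{equation}\label{sdpi}
\EE\bigl(\EE(g(X)\mid Z)\bigr)^2\leq\tfrac12\,\EE g(X)^2 .
\end{equation}

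Let $O\colon E\to L^2(\RR^n)$ be linear with
$\langle O\varphi,\psi\rangle=\langle\varphi,O\psi\rangle$ on $E$. Take for $(e_i)$
an eigenbasis of the compression of $O$ to $E$, with eigenvalues $\lambda_i$. Then
\[
\EE(\lambda_Z\mid X)=\langle O\varphi_X,\varphi_X\rangle,\qquad
\EE(\lambda_Z^2\mid X)\leq\Vert O\varphi_X\Vert_{L^2}^2 .
\]
For $g(X)=\EE(\lambda_Z\mid X)-\EE\lambda_Z$ we have
$\EE g(X)^2=\cov\bigl(\lambda_Z,\EE(g(X)\mid Z)\bigr)$. By~\eqref{sdpi} and
Cauchy--Schwarz, $\EE g(X)^2\leq\frac12\var\lambda_Z$, that is,
$\EE g(X)^2\leq\EE\var(\lambda_Z\mid X)$. Write $O\varphi_x=G_x\varphi_x$ and
$Y=X+\sqrt h\,\Gamma$. Since $\varphi_x^2$ is the density of $Y$ given $X=x$, we have
proved that
\begin{equation}\label{key}
\var\EE\bigl(G_X(Y)\mid X\bigr)\leq\EE\var\bigl(G_X(Y)\mid X\bigr).
\end{equation}

If $O$ is the multiplication by a function $G$, then~\eqref{key} and the Gaussian
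Poincar\'e inequality give
\[
\var G(Y)\leq2\,\EE\var\bigl(G(Y)\mid X\bigr)\leq2h\,\EE|\nabla G(Y)|^2 .
\]

Now let $f$ be a polynomial of degree at most $d$. Fix $x$ and set
\[
u_j(y)=\frac{h^{j/2}}{j!}\Bigl\langle\nabla^jf(x),
H_j\Bigl(\frac{y-x}{\sqrt h}\Bigr)\Bigr\rangle .
\]
These functions are orthogonal with respect to $\varphi_x^2$, and the squared norm
of $u_j$ is $h^j|\nabla^jf(x)|^2/j!$. Let $\tilde f$ be the polynomial with
$\tilde f*\gamma_h=f$. Its Hermite expansion around $x$ is $\tilde f=\sum_ju_j$.
Consider the commuting operators $D_i=y_i+2h\partial_i$ and their formal adjoints
$D_i^*=y_i-2h\partial_i$. For any polynomial $p$,
\[
D_i\varphi_x=x_i\varphi_x,\qquad
D_i^*(p\,\varphi_x)=(x_ip+2R_ip)\,\varphi_x,
\]
where $R_i=y_i-x_i-h\partial_i$ is the raising operator for the Hermite polynomials
above. Therefore $f(D)\varphi_x=f(x)\varphi_x$ and, by Taylor's formula,
$f(D^*)\varphi_x=\sum_j2^ju_j\varphi_x$. The symmetric operator
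\[
O=\tilde f-2^{-d}\bigl(f(D)+f(D^*)\bigr)
\]
thus corresponds to
\[
G_x=(1-2^{1-d})f(x)+\sum_{j=1}^{d}(1-2^{j-d})\,u_j .
\]
The term $j=d$ vanishes and $1-2^{1-d}\geq1/2$, so~\eqref{key} implies~\eqref{reg}.
\end{proof}

We turn to the cumulants of a regular vector, for which we need two norms on
tensors. Fix a positive definite matrix $\Sigma$. On each tensor power of $\RR^n$,
let
\[
W=\Sigma\otimes\id\otimes\dots\otimes\id+\dots+\id\otimes\dots\otimes\id\otimes\Sigma .
\]
Let $T$ be a tensor of order $r\geq2$ and let $F$ be a nonempty proper subset of its
legs. The \emph{flattening} $T_F$ is the tensor $T$ viewed as a linear map from
$(\RR^n)^{\otimes F}$ to $(\RR^n)^{\otimes F^c}$. Its transpose is $T_{F^c}$. Define
\[
\fl T=\max_F\ \max\bigl(\op{T_F},\ \op{W^{1/2}T_FW^{-1/2}}\bigr),\qquad
\sh T=\max_F\ \op{W^{-1/2}T_FW^{-1/2}} .
\]
Both norms are invariant under permutations of the legs, so symmetrization does not
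increase them. Since $\op W\leq r\op\Sigma$ on the spaces involved,
\begin{equation}\label{compare}
\fl T\leq r\op\Sigma\,\sh T .
\end{equation}

\begin{lemma}\label{cumulants}
Let $X$ be centered and $h$-regular, and assume that $\Sigma\geq\cov(X)$. Write
\[
\Lambda(\theta)=\log\EE e^{\langle\theta,X\rangle}
=\sum_{r\geq2}\langle\Lambda_r,\theta^r\rangle
\]
near the origin, with symmetric tensors $\Lambda_r$. Then
$\sh{\Lambda_r}\leq(6r\sqrt h)^{r-2}$ for all $r\geq 2$.
\end{lemma}

\begin{proof}
Define the Appell tensors $\mathcal A_d$ by
$e^{\langle\theta,x\rangle-\Lambda(\theta)}
=\sum_d\langle\mathcal A_d(x),\theta^d\rangle/d!$.
Then $\mathcal A_1(x)=x$, and $\EE\mathcal A_d(X)=0$ for $d\geq1$. Moreover, if $T$
is a symmetric tensor of order $d$,
\[
\nabla^j\langle T,\mathcal A_d\rangle=\frac{d!}{(d-j)!}\,T(\mathcal A_{d-j},\cdot).
\]
Let $[T]$ be the Euclidean norm of the tensor obtained by applying $\cov(X)^{1/2}$ to
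the first leg of $T$. We claim that
\[
\EE\langle T,\mathcal A_d(X)\rangle^2\leq(8hd^2)^{d-1}[T]^2 .
\]
This is an equality for $d=1$. For $d\geq2$ we use~\eqref{reg}, and we apply the
induction hypothesis to the tensors obtained from $T$ by fixing its last $j\leq d-1$
indices. The left-hand side is then at most
\[
4\sum_{j=1}^{d-1}\frac{(hd^2)^j}{j!}\,(8hd^2)^{d-j-1}[T]^2
\leq4(e^{1/8}-1)(8hd^2)^{d-1}[T]^2,
\]
which proves the claim.

Put $u=r\sqrt{8h}$. For $1\leq a,b\leq r$, view
$M_{a,b}=\EE\,\mathcal A_a(X)\otimes\mathcal A_b(X)$ as a map from tensors of order
$a$ to tensors of order $b$. We have $[T]\leq|W^{1/2}T|$ and $[T]\leq\sqrt h\,|T|$, and
the symmetrization is an orthogonal projection commuting with $W$. So the claim and
Cauchy--Schwarz give
\[
\op{W^{-1/2}M_{a,b}W^{-1/2}}\leq u^{a+b-2},\qquad\op{M_{a,b}}\leq u^{a+b}.
\]
Multiplying two copies of the generating function, we find
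\[
\Lambda(\theta+\eta)-\Lambda(\theta)-\Lambda(\eta)
=\log\Bigl(1+\sum_{a,b\geq1}
\frac{\langle M_{a,b},\theta^a\otimes\eta^b\rangle}{a!\,b!}\Bigr).
\]
Compare the terms of degree $a$ in $\theta$ and $b$ in $\eta$, where $a+b=r$. Up to
symmetrization on each side, the corresponding flattening of $\binom ra\Lambda_r$ is a
linear combination of products
\[
M_{a_1,b_1}\otimes\dots\otimes M_{a_m,b_m},\qquad\sum a_i=a,\quad\sum b_i=b .
\]
There are at most $2^{r-2}$ such products and their coefficients lie in $[-1,1]$. In
each product we use the weighted bound for the first factor and the unweighted one for
the others. This is legitimate because $W$ dominates its part acting on the legs of the
first factor. We obtain $\sh{\Lambda_r}\leq(2u)^{r-2}$.
\end{proof}

\section{The coupling construction}

To measure how far $X$ is from being a difference of two Gaussian vectors, set
\[
\Delta_s(X)=\inf\bigl\{d_{TV}(Y,\gamma_s)+d_{TV}(Y+X,\gamma_s)\bigr\},
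\]
where the infimum runs over all couplings of $X$ with a random vector $Y$. Adding
independent Gaussian noise to $Y$ shows that $\Delta_s(X)$ is non-increasing in $s$.
The goal of this section is the following estimate.

\begin{proposition}\label{coupling}
Let $X$ be a centered $h$-regular vector in $\RR^n$ and let $J\geq\max(24,\log_2n)$ be
an integer. Then
\[
\Delta_s(X)\leq3\sqrt n\,2^{-J},\quad\forall s\geq C_1J^{105}h .
\]
\end{proposition}

We shall build $Y$ so that $Y$ and $Y+X$ both have Gaussian moments up to order $J$,
apart from a negligible perturbation of $X$. The first lemma converts this into a bound
in total variation. It rests on an iterated Poincar\'e inequality, as do Fathi's
higher-order Stein kernels~\cite{F}.

\begin{lemma}\label{close}
Let $\zeta$ be a random vector with moments of all orders and Poincar\'e constant at
most $1$. Let $\Phi$ be a polynomial map with values in $\RR^n$ such that
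$\EE\op{\nabla\Phi(\zeta)}^{4J}\leq B^{4J}$, where $J\geq2$ and $B\geq1$. Assume that
$\xi=\Phi(\zeta)$ has the same moments as $\gamma_s$ up to order $J$, for some
$s\leq2$. Then, for $R=20B^2(J+1)$,
\[
d_{TV}\bigl(\xi+\sqrt R\,\Gamma,\ \gamma_{s+R}\bigr)\leq\sqrt n\,2^{-J}.
\]
\end{lemma}

\begin{proof}
Let $G$ be a smooth vector-valued function with derivatives of polynomial growth and
$\EE G(\zeta)=0$, and let $2\leq p\leq4$. Apply the Poincar\'e inequality to
$|G|^{p/2}$ and then H\"older's inequality. With all norms evaluated at $\zeta$, this
gives
\[
\Vert G\Vert_{L^p}^p\leq\Vert G\Vert_{L^2}^p
+4\Vert G\Vert_{L^p}^{p-2}\Vert\nabla G\Vert_{L^p}^2 .
\]
Since $\Vert G\Vert_{L^2}\leq\Vert\nabla G\Vert_{L^2}$, we get
$\Vert G\Vert_{L^p}\leq\sqrt5\,\Vert\nabla G\Vert_{L^p}$.

Let $f$ be a smooth function with bounded derivatives. Choosing the coefficients from
the top degree down, we find a polynomial $\pi$ of degree at most $J$ such that
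$\rho=f-\pi$ satisfies $\EE\nabla^j\rho(\xi)=0$ for $0\leq j\leq J$. Define $p_j$ by
$1/p_j=1/2-(j-1)/4J$. The inequality above, the chain rule and H\"older's inequality
yield
\[
\Vert\nabla^j\rho(\xi)\Vert_{L^{p_j}}\leq
\sqrt5\,B\,\Vert\nabla^{j+1}\rho(\xi)\Vert_{L^{p_{j+1}}},\quad1\leq j\leq J .
\]
The hypothesis on the moments gives
$\EE\bigl(\langle\xi,\nabla\pi(\xi)\rangle-s\tr\nabla^2\pi(\xi)\bigr)=0$. Hence
\begin{equation}\label{stein}
\bigl|\EE\bigl(\langle\xi,\nabla f(\xi)\rangle-s\tr\nabla^2f(\xi)\bigr)\bigr|
=\bigl|\EE\langle\xi,\nabla\rho(\xi)\rangle\bigr|
\leq\sqrt{2n}\,(\sqrt5B)^J\sup|\nabla^{J+1}f| .
\end{equation}

Let $v$ be a Borel function with $|v|\leq1$. For $0<\tau\leq1$, put
$f_\tau(y)=(v*\gamma_{R+(1-\tau)s})(\sqrt\tau\,y)$. By the heat equation,
\[
\frac d{d\tau}\EE f_\tau(\xi)=\frac1{2\tau}\,
\EE\bigl(\langle\xi,\nabla f_\tau(\xi)\rangle-s\tr\nabla^2f_\tau(\xi)\bigr).
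\]
The derivatives of a Gaussian convolution are Hermite coefficients, so Bessel's
inequality gives $|\nabla^{J+1}f_\tau|^2\leq(J+1)!\,(\tau/R)^{J+1}$. By~\eqref{stein}
the derivative in $\tau$ is at most $\sqrt n\,2^{-J}$ in absolute value. Integrating
over $\tau$ concludes the proof.
\end{proof}

The moments of $Y$ will be sums of contractions of tensors. A \emph{network} is a
finite graph, with multiple edges but no loops, in which every vertex $v$ carries a
tensor $T_v$, and the edges at $v$ are attached to distinct legs of $T_v$. The other
legs are \emph{free}. Summing over the indices along the edges produces a tensor $T$
whose legs are the free legs.

Let $F$ be a nonempty proper subset of the free legs, and order the vertices. A leg of
$T_v$ is \emph{incoming} if it belongs to $F$ or joins $v$ to an earlier vertex, and
\emph{outgoing} otherwise. The order is \emph{adapted} to $F$ if every vertex has legs
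of both kinds. The idea of using such an order to write a network as a product of
operators is due to Mingo and Speicher~\cite{MS}.

\begin{lemma}\label{network}
(i) If there is an order adapted to $F$, then $\op{T_F}\leq\prod_v\fl{T_v}$.

(ii) Assume that the network is connected and has at least two free legs. Assume also
that each vertex without free legs has two distinct neighbors with free legs. Then, for
every vertex $u$,
\[
\fl T\leq\prod_v\fl{T_v},\qquad\sh T\leq\sh{T_u}\prod_{v\neq u}\fl{T_v}.
\]
\end{lemma}

\begin{proof}
Given an adapted order, let $O_v$ be the flattening of $T_v$ from its incoming legs to
its outgoing legs. Up to permutations of the factors, $T_F$ is the composition of the
maps $O_v\otimes\id$, taken in that order. This proves~(i).

On a product of two groups of legs, $W$ splits as $W'\otimes\id+\id\otimes W''$.
Treating the two terms separately, we get for every tensor $z$
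\[
|W^{1/2}(O_v\otimes\id)z|^2\leq\fl{T_v}^2\,|W^{1/2}z|^2 .
\]
The same holds for the transpose of $O_v$. Thus both
$W^{1/2}(O_v\otimes\id)W^{-1/2}$ and $W^{-1/2}(O_v\otimes\id)W^{1/2}$ have norm at
most $\fl{T_v}$. Also $W\geq W'\otimes\id$, so
$\op{W^{-1/2}(O_u\otimes\id)W^{-1/2}}\leq\sh{T_u}$. Inserting factors
$W^{\pm1/2}W^{\mp1/2}$ in the composition, we obtain~(ii), provided that every $F$
admits an adapted order.

To find one, add two vertices $\alpha$ and $\omega$ and join them by an edge. Join
$\alpha$ to the vertices having a leg in $F$, and $\omega$ to those having a free leg
outside $F$. The new graph is $2$-connected. Indeed, it stays connected if $\alpha$ or
$\omega$ is removed. If another vertex is removed, each remaining vertex of the network
has a free leg or a remaining neighbor with a free leg, so it is still connected to the
edge $\alpha\omega$. By a theorem of Lempel, Even and Cederbaum~\cite{LEC}, the vertices
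of a $2$-connected graph with a given edge $\alpha\omega$ can be ordered so that
$\alpha$ comes first, $\omega$ comes last, and every other vertex has an earlier and a
later neighbor. This order is adapted to $F$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{coupling}]
\emph{Step 1: definition of $Y$.}
By scaling we may assume that $h=J^{-104}$. Put
\[
t=J^{-25},\qquad\varepsilon=2^{-J}\sqrt h,\qquad X'=X+\varepsilon\Gamma_0,\qquad
\Sigma=\cov(X').
\]
Then $4^{-J}h\,\id\leq\Sigma\leq2h\,\id$. The tensor norms are taken with respect to this
matrix. Let $\Lambda=\sum_r\langle\Lambda_r,\theta^r\rangle$ be the logarithmic Laplace
transform of $X'$. We have $\Lambda_2=\Sigma/2$, and for $r\geq3$ the tensors
$\Lambda_r$ are those of $X$. Lemma~\ref{cumulants} and~\eqref{compare} give
\begin{equation}\label{bounds}
\sh{\Lambda_r}\leq t^{2r-4},\qquad\fl{\Lambda_r}\leq t^{2r}\quad(2\leq r\leq4J),
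\qquad\fl{2h\,\id}\leq t^4 .
\end{equation}

We shall also need that, for a tensor $T$ of order between $2$ and $J$,
\begin{equation}\label{inverse}
\fl{W^{-1}T}\leq4J\,\sh T .
\end{equation}
To see this, note that $(W^{-1}T)_F=\int_0^\infty e^{-\tau W}T_Fe^{-\tau W}d\tau$, and that
the spectrum of $W$ lies between $w_0=4^{-J}h$ and $w_1=2Jh$. For $0\leq\beta\leq1$ we
have $\op{W^\beta e^{-\tau W}}\leq\min(w_1,1/\tau)^\beta e^{-\tau w_0/2}$. We use this on
the two sides of $W^{-1/2}T_FW^{-1/2}$, with exponents $(1/2,1/2)$ and then $(1,0)$. In
both cases the resulting factor is at most
\[
\int_0^\infty\min(w_1,1/\tau)\,e^{-\tau w_0}d\tau\leq2+\log(w_1/w_0)\leq4J .
\]

For $2\leq k\leq J$, let $P_k$ and $Q_k$ be symmetric tensors of order $k$ satisfying
\begin{equation}\label{box}
\fl{P_k}\leq t^k,\qquad\fl{Q_k}\leq t^{k-2}.
\end{equation}
Define a polynomial map by
\[
w(y,x)=\sum_{k=2}^J\Bigl(P_k\bigl(\cdot,H_{k-1}(y)\bigr)
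+Q_k\bigl(\cdot,x,H_{k-2}(y)\bigr)\Bigr).
\]
Let $X_i=X'+\sqrt{2h}\,\Gamma_i$ for $i=1,2$, and set
\[
Y=\Gamma+w(\Gamma,X_1)+\sqrt{2h}\,\Gamma_2,\qquad
Y'=Y+X'=\Gamma+w(\Gamma,X_1)+X_2 .
\]
Both vectors are centered.

\medskip
\emph{Step 2: the cumulants of $Y$ and $Y'$.}
Let $\Lambda_Y$ and $\Lambda_{Y'}$ be the cumulant generating series, regarded as formal
power series in $\theta$. Tilting the probability measure by
$e^{\langle\theta,Y-w\rangle}$ or by $e^{\langle\theta,Y'-w\rangle}$ shifts $\Gamma$ by
$\theta$ and keeps it independent of $X_1$. The first tilt does not affect $X_1$, and
the second one tilts $X'$ by $\theta$. With $Z=\langle\theta,w(\Gamma+\theta,X_1)\rangle$
we thus have
\[
\begin{split}
\Lambda_Y(\theta)&=(\tfrac12+h)|\theta|^2+\sum_{m\geq1}\frac{\kappa_m(Z)}{m!},\\
\Lambda_{Y'}(\theta)&=(\tfrac12+h)|\theta|^2+\Lambda(\theta)
+\sum_{m\geq1}\frac{\kappa'_m(Z)}{m!}.
\end{split}
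\]
Here $\kappa'_m$ is the $m$-th cumulant, computed when $\Gamma$ is standard Gaussian and
$X_1$ is an independent vector whose cumulant tensor of order $p\geq1$ is
\begin{equation}\label{tilted}
\sum_{r\geq\max(p,2)}\frac{r!}{(r-p)!}\,\Lambda_r(\theta^{r-p},\cdot)
+\mathbf 1_{\{p=2\}}\,2h\,\id .
\end{equation}
The cumulant $\kappa_m$ is computed in the same way, with the terms $r>p$ omitted.
Expanding the shifted Hermite tensors gives
\[
Z=\sum_{k,i}\binom{k-1}{i}P_k\bigl(\theta^{k-i},H_i(\Gamma)\bigr)
+\sum_{k,i}\binom{k-2}{i}Q_k\bigl(\theta^{k-1-i},X_1,H_i(\Gamma)\bigr).
\]

By Wick's formula and the moment-cumulant formula (see~\cite{PT}), the $m$-th moment of
$Z$ is a sum of networks built as follows.
\begin{itemize}
\item Take $m$ \emph{main vertices}, each carrying one term of $Z$.
\item Join their Hermite legs in pairs, never pairing two legs of the same vertex.
\item Partition their $X_1$-legs into blocks. Join the $p$ legs of each block to a new
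\emph{cumulant vertex}, which carries one term of~\eqref{tilted}.
\end{itemize}
The free legs are those which receive $\theta$. The $m$-th cumulant is the sum over the
connected networks. Every main vertex has a free leg, and a cumulant vertex without free
legs is adjacent to at least two main vertices. So Lemma~\ref{network}(ii) applies.

Consider a connected network with $j$ free legs, where $2\leq j\leq J$. Let $a$ be the
number of Hermite pairs, $b$ the number of $X_1$-legs, and $c$ the number of free legs
at cumulant vertices. The network has $\ell=a+b$ edges. Its main vertices have
$j-c+2a+b$ legs in total, and exactly $b$ of them carry a tensor $Q_k$. Its cumulant
vertices have $b+c$ legs. By~\eqref{bounds}, \eqref{box} and Lemma~\ref{network}, its
tensor $T$ satisfies
\begin{equation}\label{weight}
\fl T\leq t^{\,j+2a+b+c},\qquad\text{and}\qquad
\sh T\leq t^{\,j+2a+b+c-4}\quad\text{if }c\geq1 .
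\end{equation}
For the second bound we take for $u$ a cumulant vertex with a free leg.

Next we show that, for given $j\leq J$ and $\ell\geq1$, the numerical coefficients of all
these networks add up to at most $J^{11\ell}$. We have $m\leq\min(J,2\ell)$, and there are
at most $2J^2$ choices for each main vertex. There are at most $J^2$ Hermite legs, hence
at most $J^{2a}$ pairings. There are at most $J^b$ partitions. Only the terms $r\leq j$
of~\eqref{tilted} can occur, so there are at most $J^b$ choices for the cumulant
vertices. The binomial coefficients contribute at most $J^{2a}$, and the coefficients
in~\eqref{tilted} at most $J^b$. The total is at most
$J\,(2J^2)^{2\ell}J^{4a+3b}\leq J^{11\ell}$.

We now identify homogeneous polynomials with symmetric tensors. The series $\Lambda_Y$
involves exactly the networks with $c=0$. The only one without edges is the single vertex
$P_j$. So the part of degree $j$ of $\Lambda_Y-(\frac12+h)|\theta|^2$ equals
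\[
P_j+N_j,\qquad\text{where}\qquad
\fl{N_j}\leq t^j\sum_{\ell\geq1}(J^{11}t)^\ell\leq t^j .
\]
The difference $\Lambda_{Y'}-\Lambda_Y$ consists of $\Lambda$ and of the networks with
$c\geq1$, all of which have $b\geq1$. Exactly one of them satisfies $2a+b+c=2$. It is made
of the vertex $Q_j$ joined to the vertex $2\Lambda_2=\Sigma$, and its value is
\[
Q_j(\theta^{j-1},\Sigma\theta)=\tfrac1j\langle WQ_j,\theta^j\rangle .
\]
For all the others, $2a+b+c-2\geq\max(1,\ell-1)$. By~\eqref{weight}, the part of degree
$j$ of $\Lambda_{Y'}-\Lambda_Y$ therefore equals
\[
\Lambda_j+\tfrac1jWQ_j+N_j',\qquad\text{where}\qquad
\sh{N_j'}\leq t^{j-2}\sum_{\ell\geq1}J^{11\ell}t^{\max(1,\ell-1)}\leq3J^{-3}t^{j-2}.
\]

The tensors $N_j$ and $N'_j$ depend continuously on $(P_k,Q_k)_{2\leq k\leq J}$. Consider
the map
\[
(P_j,Q_j)_{2\leq j\leq J}\longmapsto
\bigl(-N_j,\ -jW^{-1}(\Lambda_j+N_j')\bigr)_{2\leq j\leq J}.
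\]
By~\eqref{inverse} and $J\geq24$, we have $\fl{jW^{-1}N_j'}\leq t^{j-2}/2$. We also have
$\fl{jW^{-1}\Lambda_j}\leq t^{j-2}/2$. For $j\geq3$ this follows from~\eqref{bounds}
and~\eqref{inverse}, and for $j=2$ it holds because $2W^{-1}\Lambda_2=\id/2$. So the map
sends the compact convex set defined by~\eqref{box} into itself. By Brouwer's theorem it
has a fixed point, which we use from now on. For this choice, $Y$ and $Y'$ have the same
cumulants, hence the same moments, as $\gamma_{1+2h}$ up to order $J$.

\medskip
\emph{Step 3: the Jacobian.}
The Jacobian of $w$ at $(\Gamma,X_1)$ is made of the symmetric random matrices
\[
(k-1)P_k\bigl(\cdot,\cdot,H_{k-2}(\Gamma)\bigr),\quad
(k-2)Q_k\bigl(\cdot,\cdot,X_1,H_{k-3}(\Gamma)\bigr),\quad
Q_k\bigl(\cdot,\cdot,H_{k-2}(\Gamma)\bigr).
\]
Let $M$ be of the form $T(\cdot,\cdot,H_d(\Gamma))$ or $T(\cdot,\cdot,X_1,H_d(\Gamma))$, with
$T$ symmetric and $d\leq J$, and let $p=4J$. The matrix $\EE M^p$ is a sum of networks in
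which $p$ copies of $T$ form a chain, with a free leg at each end. The Hermite legs are
paired in at most $(pd)^{pd/2}\leq(2J)^{pd}$ ways. The $X_1$-legs, if present, are
partitioned in at most $p^p$ ways into blocks of size $r\geq2$. Each block carries the
$r$-th cumulant tensor of $X_1$, whose $\flat$-norm is at most $(2pt^2)^r$
by~\eqref{bounds}.

Order the copies of $T$ along the chain, and put each cumulant vertex just after its first
neighbor. This order is adapted to the first free leg. Since $2p^2t^2\leq1$ and
$n\leq2^J$, Lemma~\ref{network}(i) gives
\[
\bigl(\EE\op M^p\bigr)^{1/p}\leq\bigl(n\op{\EE M^p}\bigr)^{1/p}\leq2(2J)^d\fl T .
\]
Using~\eqref{box} and summing over $k$, we obtain
\begin{equation}\label{jac}
\bigl(\EE\op{\nabla w(\Gamma,X_1)}^{4J}\bigr)^{1/4J}\leq
\sum_{k\geq2}6k\,(2Jt)^{k-2}\leq C .
\end{equation}

\medskip
\emph{Step 4: conclusion.}
The vector $Y$ is a polynomial function of $(\Gamma,X_1,\Gamma_2)$, and $Y'$ is a
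polynomial function of $(\Gamma,X_1,X_2)$. Both triples have Poincar\'e constant at most
$1$. Indeed, since $X$ is $h$-regular, $X_1$ has constant at most $4h$. As for the pair
$(X_1,X_2)$, it is a rotation of the pair of independent vectors
\[
\sqrt2\Bigl(X'+\sqrt h\,\frac{\Gamma_1+\Gamma_2}{\sqrt2}\Bigr),\qquad
\sqrt h\,(\Gamma_1-\Gamma_2),
\]
whose constants are at most $6h$ and $2h$. By~\eqref{jac}, Lemma~\ref{close} applies to
$Y$ and to $Y'$ with a universal constant $B$. So $Y+\sqrt R\,\Gamma_3$ and
$Y'+\sqrt R\,\Gamma_3$ are both within distance $\sqrt n\,2^{-J}$ of $\gamma_{1+2h+R}$,
where $1\leq R\leq CJ$.

Finally $Y+X=Y'-\varepsilon\Gamma_0$. Conditioning on everything except $\Gamma_3$ and
using $d_{TV}(x+\Gamma,\Gamma)\leq|x|$, we get
\[
d_{TV}\bigl(Y+X+\sqrt R\,\Gamma_3,\ Y'+\sqrt R\,\Gamma_3\bigr)
\leq\varepsilon\,\EE|\Gamma_0|\leq\sqrt n\,2^{-J}.
\]
Hence $\Delta_{1+2h+R}(X)\leq3\sqrt n\,2^{-J}$, and $1+2h+R\leq C_1J=C_1J^{105}h$.
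\end{proof}

\section{Proof of the main theorem}

We first show that representations by two Gaussian vectors can be added along a
martingale. This is a discrete counterpart of Maurey's argument in~\cite{EL} and of
Song's proof for Lipschitz images~\cite{S}. In those arguments the increments are
conditionally Gaussian, whereas here they are conditionally differences of two Gaussian
vectors.

\begin{lemma}\label{chain}
Let $X$ be an integrable random vector, let $U$ take finitely many values and let
$M=\EE(X\mid U)$. Let $\xi_u$ have the law of $X-M$ given $U=u$. Then
\[
\Delta_{s+s'}(X)\leq\Delta_s(M)+\sum_u\PP(U=u)\,\Delta_{s'}(\xi_u).
\]
Moreover $\Delta_1(X)\leq\EE|X|$.
\end{lemma}

\begin{proof}
Take any coupling $(M,Y_1)$, and draw $U$ according to its conditional law given $M$.
Given $Y_1$ and $U=u$, draw a pair $(\xi,Y_2)$ according to some coupling of $\xi_u$
which depends on $u$ only. Then $M+\xi$ has the law of $X$. Conditioning on $(U,Y_1)$, we
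get
\[
d_{TV}(Y_1+Y_2,\gamma_{s+s'})\leq d_{TV}(Y_1,\gamma_s)
+\EE\,d_{TV}\bigl(\mathrm{law}(Y_2\mid U),\gamma_{s'}\bigr).
\]
The same inequality holds with $Y_1+M$ and $Y_2+\xi$ in place of $Y_1$ and $Y_2$. Adding
the two and optimizing over the couplings proves the first assertion. For the second
one, take $Y$ standard Gaussian and independent of $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Conditioning $X$ on a fine enough finite partition, we find a finitely supported vector
$M_0$ with $\EE|X-M_0|\leq\delta/4$. By Jensen's inequality, conditional expectations of
a subgaussian vector are subgaussian.

Let $h=C_2\log(n/\delta)$, with $C_2$ so large that
\[
\frac1h\log\Bigl(e+\frac{64enh}{\delta^2}\Bigr)\leq\frac12 .
\]
As long as $\EE|M_i|^2>\delta^2/16$, we apply Proposition~\ref{decomp} to $M_i$. It
provides a variable $U_i$, and we set $M_{i+1}=\EE(M_i\mid U_i)$. This vector is finitely
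supported and subgaussian, and
\[
\EE|M_{i+1}|^2\leq\tfrac12\,\EE|M_i|^2 .
\]
The conditional laws of $M_i-M_{i+1}$ given $U_i$ are centered and $h$-regular. Since
$\EE|M_0|^2\leq n$, the procedure stops after $k\leq C\log(n/\delta)$ steps, at a vector
satisfying $\EE|M_k|\leq\delta/4$.

Choose an integer $J$ with $\max(24,\log_2n)\leq J\leq C\log(n/\delta)$ and
$3k\sqrt n\,2^{-J}\leq\delta/4$, and put $s=C_1J^{105}h$. Lemma~\ref{chain} and
Proposition~\ref{coupling} give
\[
\Delta_{2+ks}(X)\leq\EE|X-M_0|+3k\sqrt n\,2^{-J}+\EE|M_k|\leq\frac{3\delta}4 .
\]
Now $2+ks\leq C(\log(n/\delta))^{107}$, which is at most $L^2$ if the constant
in~\eqref{condL} is large enough. So there is a coupling $(X,Y)$ with
\[
d_{TV}(Y,\gamma_{L^2})+d_{TV}(Y+X,\gamma_{L^2})\leq\delta .
\]
Using maximal couplings, we extend the probability space by standard Gaussian vectors
$\Gamma_1,\Gamma_2$ such that $-Y=L\Gamma_1$ and $Y+X=L\Gamma_2$ outside an event of
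probability at most $\delta$. Adding these two identities gives the result.
\end{proof}

\section{Application to sums of large sets}

We pass from random vectors to sets by the minimax argument of Dadush, Garg, Lovett and
Nikolov~\cite{DGLN}, which was applied to Talagrand's problem in~\cite{S}. As
in~\cite{Ma}, we combine it with a theorem of Kwapie\'n~\cite{Kw}: if $g$ is a convex
function on $\RR^n$ with $\EE|g(\Gamma)|<\infty$, then
$\PP\bigl(g(\Gamma)\leq\EE g(\Gamma)\bigr)\geq1/2$.

\begin{proof}[Proof of Corollary~\ref{cor}]
Choose a compact set $A_0\subset A$ with $\gamma(A_0)>(1+\delta)/2$, and consider the
compact set $D=L(A_0+A_0)$. However two standard Gaussian vectors are coupled, they both
belong to $A_0$ with probability larger than $\delta$. By Theorem~\ref{main}, every
subgaussian vector therefore belongs to $D$ with positive probability.

Let $F$ be a finite subset of the complement of $D$, and put
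$e_\theta(x)=e^{\langle\theta,x\rangle-|\theta|^2/2}$. No law on $F$ is subgaussian, so
for every law $\mu$ on $F$ there is $\theta$ with $\int e_\theta\,d\mu>1$. By compactness,
finitely many $\theta$ suffice for all $\mu$. The minimax theorem then provides a convex
combination $g$ of the functions $e_\theta$ such that $g>1$ on $F$. The function $g$ is
convex, $g(0)\leq1$ and $\EE g(\Gamma)=1$. By Kwapie\'n's theorem, the closed convex set
$K_F=\{g\leq1\}$ has measure at least $1/2$. It contains the origin and misses $F$.

Let $(F_m)$ be an increasing sequence of such sets whose union is dense in the open set
$\RR^n\setminus D$. By Blaschke's selection theorem and a diagonal argument, we may assume
that $K_{F_m}$ converges on bounded sets to a closed convex set $K$. Then
$\gamma(K)\geq1/2$, and in particular $K$ has nonempty interior. Each interior point of
$K$ belongs to $K_{F_m}$ for all large $m$, so the interior of $K$ misses every $F_m$.
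Hence it is contained in $D$, and so is its closure $K$. This proves~(i).

For~(ii), let $X$ be a subgaussian vector with values in $B$, and let $\Gamma_1,\Gamma_2$
be given by Theorem~\ref{main}. With probability at least $\gamma(A)-\delta$ we have both
$-\Gamma_1\in A$ and $\Gamma_2=-\Gamma_1+X/L$. On this event $\Gamma_2\in A+L^{-1}B$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{lower}]
Let
\[
A=\Bigl\{y\in\RR^n;\ \sum_{i=1}^n\cos(5\pi Ly_i)\geq1\Bigr\}.
\]
Under $\gamma$, the sum has variance at most $n$ and mean $ne^{-25\pi^2L^2/2}$, which is
at least $n^{3/4}$ if $c$ is small enough. By Chebyshev's inequality, $\gamma(A)\geq2/3$
for large $n$.

If $L(y+y')\in\{-1/5,1/5\}^n$, then $\cos(5\pi Ly_i')=-\cos(5\pi Ly_i)$ for every $i$, so
$y$ and $y'$ cannot both be in $A$. Thus $L(A+A)$ misses $\{-1/5,1/5\}^n$. On the other
hand, Banaszczyk's theorem~\cite{Ban} states that if $K$ is a convex body with
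$\gamma(K)\geq1/2$ and $v_1,\dots,v_m$ have Euclidean norm at most $1/5$, then some signed
sum $\sum_i\pm v_i$ lies in $K$. Every such body therefore meets $\{-1/5,1/5\}^n$, and
cannot be contained in $L(A+A)$.
\end{proof}

\end{document}
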